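# Computability and deformation classes of closed symplectic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In each even dimension at least 8 we construct a closed manifold with an explicit sequence of symplectic forms, such that no algorithm decides whether a given member is deformation equivalent to the first. The forms are all cohomologous, and homotopic through non-degenerate 2-forms. The corresponding statement for symplectomorphism holds from dimension 6 onwards. We reduce both problems to the triviality problem for groups by attaching a growth rate to elements of the fundamental group. Under a topological hypothesis this growth rate survives arbitrary deformations of the form.

## 1. Introduction

Let $\omega,\omega'$ be symplectic forms on a closed manifold $X$. They are *symplectomorphic* if $f^*\omega'=\omega$ for some diffeomorphism $f$. They are *deformation equivalent* if, for some $f$, a smooth path of symplectic forms joins $\omega$ to $f^*\omega'$. The cohomology class may vary along this path. We call them *formally equivalent* if they are cohomologous and homotopic through non-degenerate 2-forms. The survey [Sal] discusses such relations.

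Can an algorithm decide whether two symplectic forms are equivalent? If the manifold is allowed to vary, purely topological difficulties enter. Every finitely presented group is the fundamental group of a closed symplectic 4-manifold [Go], so even simple connectivity is undecidable. The symplectic question is what remains once the manifold and the formal equivalence class are fixed.

For open manifolds, undecidability is known. Seidel proved it for simply connected Liouville domains [Se2, Corollary 6.8], and McLean proved it for Stein structures on Euclidean space [McL]. Both use symplectic homology, which draws its information from Reeb orbits at infinity. A closed manifold has no such orbits, and its Hamiltonian Floer homology is ordinary homology. As far as we know, the closed case of the question has remained open. We answer it here, and we do so also for the much coarser relation of deformation equivalence.

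The word *explicit* will have the following meaning. Finitely many smooth isotopies are fixed in advance. A form is specified by a finite list of words in these isotopies, through formula (2.1). For a finite presentation $P$ we write $G_P$ for the group it presents. The words describing $\omega_P$ below are read off directly from $P$.

**Theorem 1.1.** *Let $n\ge3$ and $l\ge m\ge2$. There is a closed Kähler manifold $(X,\omega_0)$ of real dimension $2n+2$ with the following property. It carries an explicit symplectic form $\omega_*$ and, for each presentation $P$ with $m$ generators and $l$ relators, an explicit symplectic form $\omega_P$, such that:*

1. *$\omega_*$ and all the $\omega_P$ are formally equivalent to $\omega_0$.*
2. *If $G_P$ is trivial then $\omega_P$ is symplectomorphic to $\omega_*$.*
3. *If $G_P$ is non-trivial then $\omega_P$ is not deformation equivalent to $\omega_*$.*

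*The $\omega_P$ represent infinitely many deformation classes, none of which contains $\omega_0$.*

**Theorem 1.2.** *Theorem 1.1 also holds for $n=2$ if deformation equivalence is replaced throughout by symplectomorphism.*

**Corollary 1.3.** *In each even dimension at least 8 there is a closed symplectic manifold $(X,\omega_*)$ such that no algorithm decides whether an explicit symplectic form, formally equivalent to $\omega_*$, is deformation equivalent to $\omega_*$. The same is true of symplectomorphism in each even dimension at least 6.*

*Proof of Corollary 1.3.* Fix a finitely presented group with unsolvable word problem. The Adian–Rabin construction turns a word $w$ in its generators into a presentation $P_w$ whose group is trivial exactly when $w=1$. The numbers of generators and relators of $P_w$ do not depend on $w$ (see [Mi2, Section 3]). Add trivial relators until $l\ge m$, and apply the two theorems. ∎

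Presentations of the trivial group can be enumerated, so in this family the presentations of non-trivial groups cannot. It follows that no uniformly computable sequence of integer-valued invariants separates $\omega_*$ from all the inequivalent forms $\omega_P$.

We now recall some earlier work on closed manifolds. McDuff found cohomologous, deformation equivalent forms which are not symplectomorphic [McD1]. Ruan separated deformation classes on 6-manifolds by counting holomorphic spheres [Ru]. That method is unavailable in Theorem 1.1, where $\pi_2(X)=0$. The examples closest to ours are Seidel's symplectic mapping tori of smoothly trivial automorphisms, and their simply connected blowups [Se3]. He distinguishes these from the untwisted manifolds by flux and a categorical analogue of it. His blowups are deformation equivalent to the untwisted ones, and decidability is not at issue there. In a different direction, undecidability results for semifree dg algebras were recently obtained in [MR].

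The plan of our proof is taken from [McL]. One builds a group into a symplectic manifold so that smooth topology cannot see it, uses handle slides when the group is trivial, and detects it otherwise by a growth rate. The growth of Floer homology under iteration of a monodromy map also appears in [McL, Section 6]. What we have to supply is a growth rate which makes sense on a closed manifold and is stable under deformation.

For $\gamma\in\pi_1(X)$ of infinite order we define $\Gamma(X,\omega,\gamma)$. It measures how the number of unavoidable intersections between two Lagrangians in the universal cover grows when one of them is moved by $\gamma^k$. It has three properties:

1. It is invariant under symplectomorphism.
2. It is invariant under deformation, provided that $\pi_2(X)=0$ and $\pi_1(X)$ is the fundamental group of a closed non-positively curved manifold.
3. For the flat bundles over a surface that we consider, it is positive exactly when the monodromy around $\gamma$ is non-trivial.

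Our bundles have monodromy in a product $\Phi\times\Phi$ of two free groups. This product acts on the fibre by symplectomorphisms which are smoothly isotopic to the identity, so all the total spaces are diffeomorphic. Growth rates nevertheless recover the kernel of the monodromy representation, and hence its image as an abstract group. We arrange that the image is Mihailova's subgroup [Mih] associated with $P$. As in Miller's work [Mi1], this subgroup is isomorphic to $\Phi\times\Phi$ only when $G_P$ is trivial.

The group $\pi_1(X)$ is a product of surface groups, and it is essential to the argument. We prove nothing about simply connected closed manifolds, about dimension 4, or about deformation classes in dimension 6.

Section 2 states the properties of growth rates, constructs the forms and proves the theorems. Section 3 defines the growth rate, and Sections 4 and 5 establish its properties. Two lemmas about the fibre are proved in the appendices.

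## 2. The main argument

### 2.1. Milnor fibres and flat bundles

Fix $n\ge2$ and $m\ge 2$. Let $(M,\omega_M)$ be the Milnor fibre of the $A_8$ singularity
$$x_0^2+\dots+x_{n-1}^2+x_n^9,$$
as in [KS]. It is a simply connected Liouville domain of dimension $2n$, with one $0$-handle and eight $n$-handles. It contains a chain of Lagrangian spheres $L_1,\dots,L_8$.

Take a disk with nine marked points, joined in a chain by arcs $b_1,\dots,b_8$. Its mapping class group is the braid group $\mathrm{Br}_9$, generated by the half twists $\sigma_i$ along the $b_i$. There is a homomorphism
$$\mu:\mathrm{Br}_9\to\pi_0\mathrm{Symp}(M,\partial M)$$
sending $\sigma_i$ to the Dehn twist in $L_i$. We write $I$ for the geometric intersection number of arcs, with a common endpoint counting $1/2$. Floer homology has $\mathbb Z/2$ coefficients.

**Theorem 2.1** ([KS, Theorem 1.3]). *If $\phi$ represents $\mu(\sigma)$, then $\dim HF(L_i,\phi L_j)=2I(b_i,\sigma b_j)$.*

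Let $\mathcal G$ be the group, under pointwise composition, of smooth isotopies $(\phi_u)_{u\in[0,1]}$ compactly supported in the interior of $M$ such that:

- $\phi_u=\mathrm{id}$ for $u$ near $0$;
- $\phi_u$ is symplectic and independent of $u$ for $u$ near $1$.

Let $\mathcal N$ be the space of non-degenerate 2-forms on $M$ equal to $\omega_M$ near $\partial M$. Each element of $\mathcal G$ gives a loop $u\mapsto\phi_u^*\omega_M$ in $\mathcal N$.

**Lemma 2.2.** *Let $\Phi$ be the free group on $y_1,\dots,y_m$. There are an injective homomorphism $\beta:\Phi\to\mathrm{Br}_9$ and a homomorphism $\Phi\to\mathcal G$, $v\mapsto(\phi^v_u)$, such that for every $v$ the map $\phi_1^v$ represents $\mu(\beta(v))$ and the loop $(\phi^v_u)^*\omega_M$ is contractible in $\mathcal N$.*

This is proved in Appendix A. Let $C$ be a curve of genus 2 and put $Z=C^{n+1}$. The next lemma is standard, and a proof is given in Appendix B.

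**Lemma 2.3.** *There are a Kähler form on $Z$ and a smooth ample hypersurface $F\subset Z$ which, with the induced form $\omega_F$, contains two disjoint symplectic copies $U_1,U_2$ of $M$.*

The Lefschetz hyperplane theorem gives $\pi_1(F)=\pi_1(C)^{n+1}$, and also $\pi_2(F)=0$ when $n\ge3$. The universal cover $\widetilde F$ lies in the contractible manifold $\widetilde Z$, so $\omega_F$ is exact on $\widetilde F$.

For $h=(v,w)\in\Phi\times\Phi$, let $\phi^h_u$ be the isotopy of $F$ equal to $\phi^v_u$ on $U_1$, to $\phi^w_u$ on $U_2$, and to the identity elsewhere. Then $h\mapsto\phi^h_1$ is a symplectic action of $\Phi\times\Phi$ on $F$. The preimage of $U_i$ in $\widetilde F$ is a disjoint union of copies of $U_i$. Acting on every copy lifts the action to one on $\widetilde F$ which commutes with the deck group.

Let $\Sigma=\mathbb H/\pi$ be a closed hyperbolic surface of genus $g\ge3$, with area form $\omega_\Sigma$. A homomorphism $\rho:\pi\to\Phi\times\Phi$ defines a flat bundle
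$$X_\rho=(\mathbb H\times F)/\pi,\qquad \gamma\cdot(b,x)=\big(\gamma b,\ \phi_1^{\rho(\gamma)}x\big).$$
The form $\omega_\Sigma+\omega_F$ descends to a symplectic form $\omega_\rho$ on $X_\rho$. The universal cover is $\mathbb H\times\widetilde F$ and the deck group is $\pi\times\pi_1(F)$. We identify $\pi$ with the first factor.

### 2.2. Growth rates and their properties

Let $(X,\omega)$ be a closed connected symplectic manifold and let $\gamma\in\pi_1(X)$ have infinite order. In Section 3 we define
$$\Gamma(X,\omega,\gamma)\in\{-\infty\}\cup[0,\infty].$$
For any diffeomorphism $f:X\to X'$ and symplectic form $\omega'$ on $X'$, it satisfies $\Gamma(X,f^*\omega',\gamma)=\Gamma(X',\omega',f_*\gamma)$.

**Theorem 2.4.** *Suppose that $\pi_2(X)=0$ and that $\pi_1(X)\cong\pi_1(Y)$ for a closed manifold $Y$ of non-positive sectional curvature. For every $\gamma\ne1$, the number $\Gamma(X,\omega_\tau,\gamma)$ is constant along any smooth path $\omega_\tau$ of symplectic forms.*

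**Theorem 2.5.** *Let $\gamma\in\pi$ be non-trivial. Then $\Gamma(X_\rho,\omega_\rho,\gamma)>0$ if and only if $\rho(\gamma)\ne1$.*

These are proved in Sections 4 and 5 respectively.

### 2.3. Construction of the symplectic forms

Let $X=\Sigma\times F$ and $\omega_0=\omega_\Sigma+\omega_F$. Write $\Sigma$ as the boundary of a handlebody $V$ and choose a complete system of $g$ meridian disks. Let $A_i=S^1\times[0,1]\subset\Sigma$ be disjoint annuli around their boundaries, with coordinates $(\theta,u)$. The group $\pi_1(V)$ is free on the dual loops $e_1,\dots,e_g$, where $e_i$ crosses the $i$th disk in the direction of increasing $u$.

Given $\mathbf h=(h_1,\dots,h_g)\in(\Phi\times\Phi)^g$, define $\Theta_i:A_i\times F\to F$ by $\Theta_i(\theta,u,x)=\phi_u^{h_i}(x)$. Put
$$\omega_{\mathbf h}=\begin{cases}\omega_\Sigma+\Theta_i^*\omega_F&\text{on }A_i\times F,\\ \omega_0&\text{elsewhere.}\end{cases}\tag{2.1}$$
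This is smooth because $\phi_u^{h_i}$ is symplectic and independent of $u$ near each end of $[0,1]$.

Cut $\Sigma$ along the circles $u=1$. On the cut manifold, apply $(\theta,u,x)\mapsto(\theta,u,\phi^{h_i}_ux)$ over $A_i$ and the identity elsewhere. This turns $\omega_{\mathbf h}$ into the product form, and the cuts are now reglued by the maps $\phi_1^{h_i}$. Hence $\omega_{\mathbf h}$ is symplectic, and $(X,\omega_{\mathbf h})$ is the flat bundle associated with
$$\rho_{\mathbf h}:\pi\twoheadrightarrow\pi_1(V)\to\Phi\times\Phi,\qquad e_i\mapsto h_i.$$
The image of $\rho_{\mathbf h}$ is generated by $h_1,\dots,h_g$.

**Lemma 2.6.** *Every $\omega_{\mathbf h}$ is formally equivalent to $\omega_0$.*

*Proof of Lemma 2.6.* The closed form $\Theta_i^*\omega_F-\omega_F$ is pulled back from a compactly supported form on $(0,1)\times\mathrm{int}(U_1\cup U_2)$. We have
$$H^2_c\big((0,1)\times\mathrm{int}\,M\big)\cong H^1_c(\mathrm{int}\,M)\cong H_{2n-1}(M)=0.$$
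So this form has a compactly supported primitive, and $[\omega_{\mathbf h}]=[\omega_0]$.

Write $\Theta_i^*\omega_F=\Omega_u+du\wedge\nu_u$, where $\Omega_u=(\phi^{h_i}_u)^*\omega_F$ and $\nu_u$ is a 1-form on $F$. Since $\omega_\Sigma\wedge du=0$ and $\nu_u\wedge\Omega_u^n=0$,
$$(\omega_\Sigma+\Omega_u+\lambda\,du\wedge\nu_u)^{n+1}=(n+1)\,\omega_\Sigma\wedge\Omega_u^n$$
for all $\lambda$. We may therefore deform $\omega_{\mathbf h}$ through non-degenerate forms until it equals $\omega_\Sigma+\Omega_u$ on each $A_i\times F$. By Lemma 2.2, the loop $\Omega_u$ contracts to $\omega_F$ through based loops of non-degenerate forms on $F$. This completes the homotopy to $\omega_0$. ∎

**Lemma 2.7.** *Suppose $\mathbf h'$ is obtained from $\mathbf h$ by multiplying one entry by a word in the other entries. Then $\omega_{\mathbf h'}$ is symplectomorphic to $\omega_{\mathbf h}$.*

*Proof of Lemma 2.7.* The change is precomposition with an automorphism of $\pi_1(V)$. This automorphism is induced by an orientation preserving diffeomorphism of $V$, namely a sequence of handle slides [Gri]. By Moser's theorem, its restriction to $\Sigma$ is isotopic to an area preserving diffeomorphism $\psi$. Choose a lift $\widetilde\psi$ to $\mathbb H$ whose induced automorphism $\psi_*$ of $\pi$ satisfies $\rho_{\mathbf h'}=\rho_{\mathbf h}\circ\psi_*$. Then $\widetilde\psi\times\mathrm{id}_F$ descends to a symplectomorphism $X_{\rho_{\mathbf h'}}\to X_{\rho_{\mathbf h}}$. ∎

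Now take $g=3m+l$. For $P=\langle y_1,\dots,y_m\mid r_1,\dots,r_l\rangle$, put
$$\mathbf h_P=\big((y_1,y_1),\dots,(y_m,y_m),\ (1,r_1),\dots,(1,r_l),\ 1,\dots,1\big),$$
$$\mathbf h_*=\big(1,\dots,1,\ (y_1,1),\dots,(y_m,1),\ (1,y_1),\dots,(1,y_m)\big).$$
There are $2m$ trivial entries at the end of $\mathbf h_P$ and $m+l$ at the start of $\mathbf h_*$. Our forms are $\omega_P=\omega_{\mathbf h_P}$ and $\omega_*=\omega_{\mathbf h_*}$.

### 2.4. Proof of the computability results

Let $H_P\subset\Phi\times\Phi$ be generated by the entries of $\mathbf h_P$. It contains the diagonal, and hence every conjugate of each $(1,r_j)$. Therefore
$$H_P=\{(v,w): v=w\text{ in }G_P\}.$$
In particular $H_P$ has index $|G_P|$.

We use the following fact twice.

$(\ast)$ *In a non-abelian free group or a hyperbolic surface group, two non-trivial normal subgroups cannot commute.*

Indeed, centralizers of non-trivial elements in these groups are cyclic, and there are no non-trivial cyclic normal subgroups.

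**Lemma 2.8** (compare [Mi1]). *If $H_P$ is isomorphic to $\Phi\times\Phi$, then $G_P$ is trivial.*

*Proof of Lemma 2.8.* Write $H_P$ as an internal direct product $N_1\times N_2$ of non-trivial subgroups. The two projections $H_P\to\Phi$ are surjective, so by $(\ast)$ each kills one of $N_1,N_2$. They cannot kill the same one, because together they are injective. After relabelling we have $N_1\subset\Phi\times1$ and $N_2\subset1\times\Phi$. Surjectivity makes both inclusions equalities, so $H_P$ has index 1. ∎

**Lemma 2.9.** *Suppose that $X_\rho$ and $X_{\rho'}$ are symplectomorphic, or that $n\ge3$ and they are deformation equivalent. Then $\rho$ and $\rho'$ have isomorphic images.*

*Proof of Lemma 2.9.* Let $f:X_\rho\to X_{\rho'}$ be the diffeomorphism in question. It induces an automorphism $f_*$ of
$$\Pi_0\times\dots\times\Pi_{n+1},\qquad \Pi_0=\pi,\quad \Pi_i=\pi_1(C)\ \text{ for } i\ge1.$$
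For fixed $j$, the projections of the groups $f_*\Pi_i$ to $\Pi_j$ are commuting normal subgroups which generate $\Pi_j$. By $(\ast)$ exactly one is non-trivial. Every $i$ occurs in this way for some $j$, since $f_*$ is injective. Hence $f_*$ permutes the factors. As $\Sigma$ and $C$ have different genera, $f_*\pi=\pi$.

For non-trivial $\gamma\in\pi$ we have
$$\Gamma(X_\rho,\omega_\rho,\gamma)=\Gamma(X_\rho,f^*\omega_{\rho'},\gamma)=\Gamma(X_{\rho'},\omega_{\rho'},f_*\gamma).$$
In the deformation case the first equality is Theorem 2.4 with $Y=\Sigma\times Z$. That theorem applies because $\pi_2(X_\rho)=\pi_2(F)=0$. By Theorem 2.5, $f_*$ carries $\ker\rho$ onto $\ker\rho'$. Thus $\pi/\ker\rho\cong\pi/\ker\rho'$. ∎

*Proof of Theorems 1.1 and 1.2.* Part (1) is Lemma 2.6.

If $G_P$ is trivial, the first $m+l$ entries of $\mathbf h_P$ generate $\Phi\times\Phi$. By Lemma 2.7 we can use them to change the last $2m$ entries into those of $\mathbf h_*$. The new entries also generate, so we can use them in turn to make the first $m+l$ entries trivial. This proves (2).

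The monodromy groups of $\omega_P$ and $\omega_*$ are $H_P$ and $\Phi\times\Phi$. So (3) follows from Lemmas 2.8 and 2.9.

The monodromy group of $\omega_0$ is trivial, while $H_P$ never is. Finally, take the relators $y_1^d,y_2,\dots,y_m,1,\dots,1$ with $d\geq 1$. Then $H_P$ has index $d$, and so has Euler characteristic $d(m-1)^2$. These groups are pairwise non-isomorphic, and Lemma 2.9 gives the last assertion. ∎

## 3. Definition of the growth rate

Let $(X,\omega)$ be closed and connected, with universal cover $\widetilde X$. Let $\gamma$ be a deck transformation of infinite order and let $q:\widetilde X\to\widetilde X/\langle\gamma\rangle$ be the quotient map. Lagrangian submanifolds of $\widetilde X$ are assumed to be properly embedded and without boundary.

We call a Lagrangian $\Lambda$ *vertical* if $q|_\Lambda$ is proper. We call a Lagrangian $\Lambda'$ *horizontal* if $q(\Lambda')$ is relatively compact. In that situation $\Lambda\cap\Lambda'$ is compact. So a small Hamiltonian perturbation, supported in any given neighbourhood of this set, makes the intersection transverse and finite. Define
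$$\iota(\Lambda,\Lambda')=\min_\psi\ \#\big(\psi(\Lambda)\cap\Lambda'\big).$$
Here $\psi$ runs over the time one maps of compactly supported Hamiltonians for which the intersection is transverse. If $\Lambda$ is vertical then so is $\gamma^k\Lambda$.

**Definition 3.1.** The *growth rate* of $\gamma$ is
$$\Gamma(X,\omega,\gamma)=\sup_{\Lambda,\Lambda'}\ \limsup_{k\to\infty}\frac{\log\iota(\gamma^k\Lambda,\Lambda')}{\log k}.$$
The supremum is over vertical $\Lambda$ and horizontal $\Lambda'$, and $\log0=-\infty$.

**Lemma 3.2.** *If a symplectomorphism $\Psi:\widetilde X\to\widetilde X'$ satisfies $\Psi\gamma=\gamma'\Psi$, then $\Gamma(X,\omega,\gamma)=\Gamma(X',\omega',\gamma')$.*

*Proof of Lemma 3.2.* The map $\Psi$ induces a homeomorphism of the cyclic quotients, so it gives bijections between vertical Lagrangians and between horizontal Lagrangians. It also conjugates the groups of compactly supported Hamiltonian diffeomorphisms, so it preserves $\iota$. ∎

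In particular $\Gamma$ depends only on the conjugacy class of $\gamma$, and it is natural under diffeomorphisms as stated in Section 2.2. Note that $\Psi$ is not required to respect any other deck transformation.

## 4. Deformations of the symplectic form

This section proves Theorem 2.4. Moser's argument fails on $X$ when the cohomology class varies. We run it instead on the cyclic cover, where the forms are exact. The issue is then whether the Moser vector field is complete.

Primitives of controlled growth on covers were studied by Gromov [Gro], and in non-positive curvature by Cao–Xavier [CX] and Jost–Zuo [JZ]. Moser's argument on non-positively curved Kähler manifolds is due to McDuff [McD2]. We need a version which is equivariant under one deck transformation.

**Lemma 4.1.** *Let $Y$ be closed and non-positively curved, let $\gamma\in\pi_1(Y)$ be non-trivial, and let $\eta$ be a closed 2-form on $Y$. The lift of $\eta$ to $\widetilde Y$ has a $\gamma$-invariant primitive $\alpha$ with $|\alpha(y)|\le c\,(1+d(y,y_0))$, for some constant $c$ and point $y_0$.*

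*Proof of Lemma 4.1.* The isometry $\gamma$ translates a geodesic $\ell\subset\widetilde Y$. The normal exponential map of $\ell$ is a diffeomorphism. So we can define $r_\lambda(\exp\xi)=\exp(\lambda\xi)$ for $\xi$ normal to $\ell$ and $\lambda\in[0,1]$. These maps commute with $\gamma$.

The map $r_1$ is the identity, and $r_0$ is the nearest point projection to $\ell$, which is 1-Lipschitz. Convexity of the distance function gives
$$d(r_\lambda y,r_\lambda y')\le\lambda\, d(y,y')+(1-\lambda)\,d(r_0y,r_0y')\le d(y,y').$$
Also $|\partial_\lambda r_\lambda(y)|=d(y,\ell)$. Since $r_0$ factors through a line, $r_0^*\eta=0$. By the homotopy formula,
$$\alpha_y(\xi)=\int_0^1\eta\big(\partial_\lambda r_\lambda(y),\,dr_\lambda(\xi)\big)\,d\lambda$$
is a primitive of $\eta$. It is $\gamma$-invariant, and $|\alpha(y)|\le\|\eta\|_\infty\,d(y,\ell)$. ∎

*Proof of Theorem 2.4.* Since $Y$ is aspherical, there is a smooth map $p:X\to Y$ inducing the given isomorphism on $\pi_1$. Since $\pi_2(X)=0$, the space $Y$ is obtained from $X$, up to homotopy, by attaching cells of dimension at least 4. Hence $p^*$ is an isomorphism on $H^2$.

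Choose closed forms $\eta_i$ on $Y$ whose pullbacks give a basis of $H^2(X;\mathbb R)$, and fix a metric on $X$. Hodge theory gives
$$\partial_\tau\omega_\tau=\sum_i c_i(\tau)\,p^*\eta_i+d\zeta_\tau,$$
with $c_i$ and $\zeta_\tau$ smooth in $\tau\in[0,1]$.

Let $\alpha_i$ be the primitives from Lemma 4.1, and let $\widetilde p:\widetilde X\to\widetilde Y$ be the equivariant lift of $p$. Define a vector field $W_\tau$ on $\widetilde X$ by
$$\omega_\tau(W_\tau,\cdot)=-\sum_ic_i(\tau)\,\widetilde p^{\,*}\alpha_i-\zeta_\tau .$$
It is $\gamma$-invariant. By compactness of $X$, the map $\widetilde p$ is Lipschitz, the $\zeta_\tau$ are uniformly bounded and the $\omega_\tau$ are uniformly non-degenerate. Thus
$$|W_\tau(x)|\le c'\,(1+d(x,x_0))$$
for a constant $c'$ and a point $x_0$.

The lifted metric is complete, so by Gronwall's inequality the flow $\Psi_\tau$ of $W_\tau$ exists in both directions on all of $[0,1]$. It consists of diffeomorphisms commuting with $\gamma$, and Moser's computation gives $\Psi_\tau^*\omega_\tau=\omega_{\tau=0}$. The theorem now follows from Lemma 3.2. ∎

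## 5. Growth rates of flat bundles

This section proves Theorem 2.5. Let $\gamma\in\pi$ be non-trivial, with translation length $a$ in $\mathbb H$. In Fermi coordinates along its axis the hyperbolic metric is $dr^2+\cosh^2r\,dt^2$. Putting $s=\sinh r$ gives
$$\widetilde X_\rho=\mathbb R^2_{t,s}\times\widetilde F,\qquad \omega_\rho=dt\wedge ds+\omega_F,\qquad\gamma(t,s,x)=\big(t+a,\ s,\ \phi_1^{\rho(\gamma)}x\big).$$

### 5.1. An upper bound

**Lemma 5.1.** *If $\rho(\gamma)=1$, then $\iota(\gamma^k\Lambda,\Lambda')$ is bounded in $k$ for every vertical $\Lambda$ and horizontal $\Lambda'$.*

*Proof of Lemma 5.1.* Put $Q=\mathbb R_s\times\widetilde F$, so that $\gamma$ acts on $\mathbb R_t\times Q$ by translation. Since $\Lambda'$ is horizontal, it lies in $\mathbb R\times\mathrm{int}\,K$ for some compact $K\subset Q$. Choose a compactly supported function $\chi$ on $Q$ equal to 1 near $K$.

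Let $\psi_\tau$ be the Hamiltonian flow of $as\chi$, with the sign convention for which it translates $t$ by $a\tau$ on $\mathbb R\times K$. The flow is complete, since its vector field is independent of $t$ and supported in $\mathbb R\times\mathrm{supp}\,\chi$. It preserves $\mathbb R\times K$, and $\psi_k=\gamma^k$ there. Therefore
$$\Lambda_k:=\psi_{-k}(\gamma^k\Lambda)$$
agrees with $\Lambda$ inside $\mathbb R\times K$.

Only the part of $\gamma^k\Lambda$ in $\mathbb R\times\mathrm{supp}\,\chi$ moves. This part is compact because $\Lambda$ is vertical, so it sweeps out a compact set in time $k$. Multiply the Hamiltonian by a compactly supported function of $t$ equal to 1 near that set. The motion of $\gamma^k\Lambda$ is unchanged. So $\Lambda_k$ is the image of $\gamma^k\Lambda$ under a compactly supported Hamiltonian isotopy.

Now fix one Hamiltonian perturbation $\psi'$, compactly supported in $\mathbb R\times\mathrm{int}\,K$, with $\psi'(\Lambda)$ transverse to $\Lambda'$. Then $\psi'(\Lambda_k)$ and $\psi'(\Lambda)$ agree near $\Lambda'$. Hence $\iota(\gamma^k\Lambda,\Lambda')\le\#(\psi'(\Lambda)\cap\Lambda')$ for every $k$. ∎

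### 5.2. A lower bound

Fix one copy $\widetilde U\subset\widetilde F$ of $U_1$ and identify it with $M$.

**Lemma 5.2.** *Let $L,L'$ be Lagrangian spheres in the interior of $\widetilde U$. For $t_0\in\mathbb R$,*
$$\iota\big(\{t=t_0\}\times L,\ \{s=0\}\times L'\big)\ge\dim HF(L,L'),$$
*where Floer homology is computed in $M$.*

*Proof of Lemma 5.2.* Let $\psi$ be generated by a Hamiltonian supported in $(-R,R)^2\times\mathrm{int}\,K$. Here $R>|t_0|$, and $K\subset\widetilde F$ is a compact set containing $\widetilde U$ in its interior. The group $\pi_1(F)$ is residually finite, so $K$ embeds in a finite cover $F'$ of $F$.

Put $T=\mathbb R^2/(2R\mathbb Z)^2$. The two lines project to circles $S,S'\subset T$ meeting in one point. The Hamiltonian extends by zero to the closed manifold $T\times F'$, and the intersection points to be counted become those of $\psi(S\times L)$ with $S'\times L'$.

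The symplectic form of $T\times F'$ vanishes on spheres. Both Lagrangians are $\pi_1$-injective, so it also vanishes on disks bounded by either one. Next consider a cylinder with one boundary circle on each Lagrangian. The classes of $S$ and $S'$ are independent in $H_1(T)$, so both boundary loops are contractible in their Lagrangians. The cylinder therefore caps off to a sphere and has zero area.

Floer's theory [Fl] thus applies. When the intersection is transverse, the number of intersection points is at least $\dim HF(S\times L,S'\times L')$. For a product almost complex structure every Floer strip is constant in $T$, as one sees by lifting to the plane. So this group is $HF(L,L')$ computed in $F'$.

It remains to compare $F'$ with $M$. Choose the almost complex structure to be of contact type near the boundary of this copy of $M$. Lift a Floer strip to $\widetilde F$ so that its boundary lies in $\widetilde U$. Since $\omega_F$ is exact on $\widetilde F$ and $H^1(M)=0$, the Liouville form of $\widetilde U$ extends to a global primitive. The argument of [AS, Lemma 7.2] now applies: by Stokes' theorem and the contact type condition, the part of the strip outside $\widetilde U$ has non-positive energy. So the strip stays in $\widetilde U$, and the two Floer complexes coincide. ∎

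**Lemma 5.3.** *For every non-trivial $v\in\Phi$ there are $i,j$ with*
$$\limsup_{k\to\infty}\frac{\log I(b_i,\beta(v)^kb_j)}{\log k}>0.$$

*Proof of Lemma 5.3.* Suppose that the isotopy class of every $b_j$ had a finite orbit under $\beta(v)$. A positive power of $\beta(v)$ would then fix them all, and so would commute with every $\sigma_j$. As $\beta$ is injective, this power of $v$ would be central in $\Phi$, which is impossible. Hence for some $j$ the arcs $c_k=\beta(v)^kb_j$ are pairwise non-isotopic.

We count the isotopy classes of arcs $c$ joining two marked points with $I(b_i,c)\le R$ for all $i$. Leave aside the eight classes $b_i$. Put $c$ in minimal position with the chain $b_1\cup\dots\cup b_8$, and cut the disk along the chain. The result is an annulus whose inner boundary has 16 sides. The arc $c$ falls into at most $8R+1$ disjoint pieces, with ends on the sides or corners of the inner boundary.

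Such pieces have a finite number $d$ of isotopy types, where ends may slide within a side. As usual with normal coordinates, the number of pieces of each type determines $c$ up to isotopy. So there are at most $(8R+2)^d+8$ classes.

Consequently there is $\epsilon>0$ such that, for every large $N$, some $k\le N$ satisfies $\max_iI(b_i,c_k)\ge\epsilon N^{1/d}$. These $k$ tend to infinity with $N$, so for some $i$ the upper limit is at least $1/d$. ∎

*Proof of Theorem 2.5.* If $\rho(\gamma)=1$, then $\Gamma\le0$ by Lemma 5.1.

Otherwise write $\rho(\gamma)=(v,w)$. Exchanging the roles of $U_1$ and $U_2$ if necessary, we may assume $v\ne1$. Take $i,j$ from Lemma 5.3 and put
$$\Lambda=\{t=0\}\times L_j,\qquad\Lambda'=\{s=0\}\times L_i,$$
with both spheres in $\widetilde U$. The hypersurface $t=0$ maps properly to the cyclic quotient, so $\Lambda$ is vertical. The set $\{s=0\}\times\widetilde U$ is $\gamma$-invariant with compact quotient, so $\Lambda'$ is horizontal.

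We have $\gamma^k\Lambda=\{t=ka\}\times(\phi_1^v)^kL_j$. Lemma 5.2 and Theorem 2.1 give
$$\iota(\gamma^k\Lambda,\Lambda')\ge2I(b_i,\beta(v)^kb_j).$$
Hence $\Gamma>0$. ∎

## Appendix A. Smoothly trivial braids

*Proof of Lemma 2.2.* Let $\mathcal K$ be the kernel of the map $\mathrm{Br}_9\to\pi_0\mathrm{Diff}(M,\partial M)$ induced by $\mu$.

*Step 1: $\mathcal K$ contains a free group of rank 2.*

Suppose $n$ is even. The Dehn twist then has finite order $d$ up to compactly supported smooth isotopy of $T^*S^n$ (see [Se1] for $n=2$ and [KRW] in general). So $\sigma_1^{2d}$ and $\sigma_2^{2d}$ lie in $\mathcal K$. They generate a free group, because their images
$$\begin{pmatrix}1&2d\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-2d&1\end{pmatrix}$$
under $\mathrm{Br}_3\to SL_2(\mathbb Z)$ do.

Suppose $n$ is odd, so that $n\ge3$. Since $9\equiv1\pmod 8$, the boundary $\partial M$ is the standard sphere [Br]. Thus $\widehat M=M\cup D^{2n}$ is a closed, $(n-1)$-connected, almost parallelizable manifold. For such manifolds, the orientation preserving mapping classes acting trivially on $H_n$ form an extension of an abelian group by an abelian group [Kr, Theorem 2].

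The kernel of $\pi_0\mathrm{Diff}(M,\partial M)\to\pi_0\mathrm{Diff}(\widehat M)$ is a quotient of the fundamental group of the oriented frame bundle of $\widehat M$, which has order at most 2. So the subgroup of $\pi_0\mathrm{Diff}(M,\partial M)$ acting trivially on $H_n(M)$ is solvable.

The intersection form is skew and $L_1\cdot L_2=\pm1$, so the span of $[L_1],[L_2]$ is an orthogonal direct summand of $H_n(M)$. By the Picard–Lefschetz formula, $\sigma_1\sigma_2$ has order 6 on this summand and acts trivially on its complement. Hence $(\sigma_1\sigma_2)^6$ acts trivially on $H_n(M)$, and likewise so does $(\sigma_2\sigma_3)^6$.

These two braids are the squares of Dehn twists about two curves in the marked disk with geometric intersection number 2. They therefore generate a free group of rank 2 [FM, Theorem 3.14]. Its image in $\pi_0\mathrm{Diff}(M,\partial M)$ is solvable, so some term of its derived series lies in $\mathcal K$. That term is a non-abelian free group.

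*Step 2: the loops in $\mathcal N$.*

Let $E\subset\mathcal K$ be free of rank 2. Represent its two generators by symplectomorphisms, and choose smooth isotopies from the identity to them. This defines a homomorphism $E\to\mathcal G$ whose endpoints represent $\mu|_E$.

The map $\mathcal G\to\pi_1(\mathcal N,\omega_M)$ is a homomorphism. Indeed, the path $\phi_u\psi_u$ is homotopic, with fixed ends, to $\phi_u$ followed by $\phi_1\psi_u$, and $(\phi_1\psi_u)^*\omega_M=\psi_u^*\omega_M$.

The space $\mathcal N$ consists of the sections of a fibre bundle with prescribed values near $\partial M$. Dually to the handle decomposition of Section 2.1, $M$ is built from a collar of $\partial M$ by attaching $n$-handles and one $2n$-handle. Restricting sections to the union of the collar and the $n$-handles is a fibration. Up to weak equivalence, its base is a product of $n$-fold loop spaces and its fibre is a $2n$-fold loop space. Both have abelian fundamental group, so $\pi_1(\mathcal N,\omega_M)$ is metabelian.

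The second derived subgroup of $E$ therefore maps trivially to $\pi_1(\mathcal N,\omega_M)$. This subgroup is free of infinite rank. Define $\beta$ by sending $y_1,\dots,y_m$ to distinct members of a basis of it, and compose with $E\to\mathcal G$. ∎

## Appendix B. Milnor fibres in a closed manifold

*Proof of Lemma 2.3.* Choose two points of $Z$ and a high power of an ample line bundle. We can then prescribe the 10-jets of sections at both points, and the sections with vanishing 10-jets there have no other base points. Let $s_1$ be a section which is non-zero at both points.

By Bertini's theorem there is a section $s_0$, cutting out a hypersurface which is smooth away from the two points, such that $s_0/s_1$ has the 10-jet of
$$f=x_0^2+\dots+x_{n-1}^2+x_n^9$$
at each of them. By finite determinacy we may choose holomorphic coordinates near each point in which $s_0/s_1=f$.

Take any Kähler form on $Z$. In these coordinates it has a local potential $\varphi$ with $\varphi(0)=0$ and $\varphi\ge2c|x|^2$ near $0$, for some $c>0$. Replace $\varphi$ by a regularized maximum of $\varphi$ and $\delta+c|x|^2$, with $\delta>0$ small. The new Kähler form is a constant multiple of the standard one on a small ball $|x|\le r$ about each point.

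For small $\epsilon\ne0$, the hypersurface $F=\{s_0=\epsilon s_1\}$ is smooth and contains two disjoint copies of $\{f=\epsilon,\ |x|\le r\}$. The zero set of $f$ is transverse to every sphere about the origin, so for $\epsilon$ small these domains are Liouville deformation equivalent to $M$. Their completions are therefore exact symplectomorphic to that of $M$. Contracting along the Liouville flow embeds $(M,c'\omega_M)$ in each of them, for any sufficiently small $c'>0$. Dividing the Kähler form by $c'$ finishes the proof. ∎
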